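\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3.2cm,bottom=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1} (#2).}

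\title[Symmetry enhancement in the $N$-clock model]{Emergence of an exact rotation symmetry\\ in the planar $N$-clock model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the planar $N$-clock model has a hidden continuous symmetry at every inverse temperature $\beta\le cN^2$. Each Gibbs state can be coupled with a field whose law is exactly invariant under all rotations of the circle, in such a way that the difference has summable covariance. Hence every scaling limit of larger order than white noise is rotation invariant. The result requires no low temperature assumption, and it holds for all smooth nearest neighbor potentials, ferromagnetic or not. For weak $p$-periodic perturbations of the $XY$ model we construct such a coupling under the condition $p^2\eta>4$ predicted by Jos\'e, Kadanoff, Kirkpatrick, and Nelson, where $\eta$ is the true decay exponent. This includes the Berezinskii--Kosterlitz--Thouless point for every $p\ge5$.
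\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A spin system may look more symmetric from far away than its Hamiltonian is. The standard example is the planar $N$-clock model, whose spins take $N$ equally spaced values on the circle. Its Hamiltonian is invariant under $N$ rotations only. Nevertheless, over a wide range of temperatures it is expected to behave like the $XY$ model, which is invariant under all rotations. This enhancement of symmetry was predicted in \cite{JKKN,EPS}.

At zero temperature, Cicalese, Orlando, and Ruf \cite{COR,COR2} compared the two models by $\Gamma$-convergence, as the lattice spacing $\e$ vanishes and $N$ diverges. They recover the asymptotics of the $XY$ model when $N\gg1/\e$. For $N\ll1/\e$ the discreteness of the spins survives in the limit as an energy of $BV$ type. At positive temperature, Fr\"ohlich and Spencer \cite{FS} showed that a fixed large $N$ already gives a phase with power law decay of correlations.

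In this paper we prove the enhancement of symmetry itself, at positive temperature and for fixed $N$. We show that, up to a short-range error, the clock field \emph{is} a field with a rotation invariant law. We do not have to identify its continuum limit in order to do so. For this reason the result applies also where no limit is known, for instance at the Berezinskii--Kosterlitz--Thouless (BKT) transition or in presence of frustration.

Let $\TT=\RR/2\pi\ZZ$ and let $\iota$ be the imaginary unit. A clock configuration assigns to each $x\in\ZZ^2$ an angle $\varphi_x\in\frac{2\pi}{N}\ZZ/2\pi\ZZ$, and hence a spin $u_x=\exp(\iota\varphi_x)$. We consider Gibbs measures with formal density
\begin{equation}\label{eq:clock}
\exp\Big(-\sum_{e=\langle x,y\rangle}V_e(\varphi_x-\varphi_y)\Big),\qquad V_e\in C^2(\TT),\quad V_e''\le K ,
\end{equation}
where each nearest neighbor edge is counted once and $K>0$. The potentials may vary from edge to edge, and they need not be even or ferromagnetic. The \emph{standard} model at inverse temperature $\beta$ has $V_e=-\beta\cos$ and $K=\beta$. The $XY$ model has the same potential, with angles in all of $\TT$. We denote its BKT point by $\beta_c$.

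The relevant relation between $N$ and $K$ can be guessed from the spin wave approximation. There the average of $\exp(\iota N\varphi_x)$ over the fluctuations up to scale $L$ has size $L^{-N^2/(4\pi K)}$. The total effect of the anisotropy on a box of side $L$ is thus of order
\begin{equation}\label{eq:heuristic}
L^{\,2-N^2/(4\pi K)} ,
\end{equation}
which vanishes if $N^2>8\pi K$. This computation ignores vortices. It also ignores that pairs of anisotropic terms change the stiffness at every scale. Our main theorem takes both effects into account.

\begin{theorem}\label{thm:clock}
For every $\gamma>0$ there is a constant $C_\gamma$ with the following property. Assume that $N\ge4$ and $N^2\ge C_\gamma K$, and let $u$ be distributed according to any Gibbs measure of \eqref{eq:clock}. Then $u$ can be coupled with a random field $\psi\colon\ZZ^2\to\CC$, $|\psi_x|\le1$, in such a way that:
\begin{itemize}[leftmargin=*]
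\item[i)] (Exact symmetry) For every $t\in\RR$ the fields $e^{\iota t}\psi$ and $\psi$ have the same law.
\item[ii)] (Short-range error) For all $x,y\in\ZZ^2$
\[
\big|\EE\big[(u_x-\psi_x)\overline{(u_y-\psi_y)}\big]\big|\le C_\gamma(1+|x-y|)^{-\gamma}.
\]
\item[iii)] (Selection rule) If $x_1,\dots,x_n$ have mutual distances at least $d\ge1$ and $s_1,\dots,s_n\in\{\pm1\}$ have nonzero sum, then $|\EE[u_{x_1}^{s_1}\cdots u_{x_n}^{s_n}]|\le C_{\gamma,n}d^{-\gamma}$.
\end{itemize}
\end{theorem}

The order $N^2$ is the correct one, since the standard model has magnetized states for $\beta\ge CN^2$ by the Peierls argument. The symmetry of the Hamiltonian gives information on the correlations in iii) only if $\sum_j s_j\notin N\ZZ$.

To pass to the continuum, we set $u^\e(f):=\e^2\sum_xf(\e x)u_x$ for $f\in C_c(\RR^2)$, and we define $\psi^\e(f)$ in the same way.

\begin{corollary}\label{cor:limit}
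Let $N\ge4$ and $N^2\ge C_3K$. Then
\begin{equation}\label{eq:white}
\EE|u^\e(f)-\psi^\e(f)|^2\le C_f\,\e^2\qquad\text{for }0<\e\le1 .
\end{equation}
If $\e a_\e\to0$, then every subsequential limit of $a_\e u^\e$, in the sense of finite dimensional distributions, is invariant under all rotations. In the free state of the standard model with $\beta\ge\beta_c$ we have $\EE|u^\e(f)|^2\ge c_f\,\e$ for every nonzero $f\ge0$ and small $\e$.
\end{corollary}

More generally, the error \eqref{eq:white} is negligible in the free state of the standard model whenever the susceptibility is infinite.

Our second result concerns the exact threshold in \eqref{eq:heuristic}. Let $\Upsilon(\beta)$ be the stiffness (helicity modulus) of the $XY$ model, defined in Subsection~\ref{sec:XY}. For $\beta\ge\beta_c$ the correlations of this model decay with the exponent $\eta(\beta)=1/(2\pi\Upsilon(\beta))$, and $\eta(\beta_c)=1/4$, see \cite{OAI}.

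\begin{theorem}\label{thm:field}
Let $\beta>0$, $p\ge4$, and $R\ge1$. Assume that $p^2>8\pi\Upsilon(\beta)$, and let $\gamma>0$ satisfy $4\pi\Upsilon(\beta)(2+\gamma)<p^2$. Then there are $h,C>0$ with the following property. For each $x$ let $W_x$ be a Borel function of the angles within distance $R$ of $x$, invariant under the rotation by $2\pi/p$, with $|W_x|\le h$. Then, for every Gibbs measure on $\TT^{\ZZ^2}$ with formal density
\[
\exp\Big(\beta\sum_{\langle x,y\rangle}\cos(\theta_x-\theta_y)-\sum_xW_x(\theta)\Big),
\]
the field $u_x=\exp(\iota\theta_x)$ can be coupled with a field $\psi$ satisfying i) and ii) of Theorem~\ref{thm:clock}, with $C$ in place of $C_\gamma$.
\end{theorem}

For $\beta\ge\beta_c$ the hypothesis reads $p^2\eta(\beta)>4$, which is the criterion of \cite{JKKN}. At $\beta_c$ it holds exactly for $p\ge5$, and we may then take $\gamma=17/16$. For the crystal field $W_x=-h\cos(p\theta_x)$, the left-hand side of \eqref{eq:white} is then $O(\e^{17/16})$, while $\EE|u^\e(f)|^2\ge c_f\e$ in the free state. So the fivefold anisotropy disappears in the scaling limit at the BKT point. The same method compares the exponents of the clock model and of the $XY$ model.

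\begin{corollary}\label{cor:exponent}
Let $\beta\ge\beta_c$ and $\zeta<\eta(\beta)$. If $N$ is large enough, then the free state of the standard model satisfies $n^{-\eta(\beta)-o(1)}\le\EE[u_0\overline{u_{ne_1}}]\le Cn^{-\zeta}$ as $n\to\infty$.
\end{corollary}

Gaussian limits and precise asymptotics are known for Coulomb gases \cite{Fal}, for integer valued height functions \cite{BPR,OAI2}, and for the Villain and $XY$ models \cite{OAI2,OAI,PW}. Each of these models has either vortices or a periodic potential, while the clock model has both. In \cite{vEKO} it is shown that fine discretizations of Gibbs states of continuous spins are Gibbs states for a modified interaction. Theorem~\ref{thm:clock} goes in the opposite direction and starts from the given interaction. We are not aware of an earlier proof of rotation invariance for the standard clock model, for non-ferromagnetic potentials, or near the BKT point.

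Some natural questions are not answered here. The constant $C_\gamma$ is not optimal, so Theorem~\ref{thm:clock} does not decide whether the five-state clock model has an intermediate phase. We do not identify the scaling limit, and we do not prove a converse to Theorem~\ref{thm:field}.

We end with an outline of the proof. After two rounds of resampling, the clock model becomes a model with continuous spins in which all the anisotropy sits on a sparse random set of \emph{charged defects}. An isolated group of such defects is surrounded by a wide annulus where the interaction is rotation invariant. Inside the annulus we replace the weight of the group by its average over all rotations, which we call a \emph{neutral defect}. A quantitative Mermin--Wagner argument shows that this changes the partition function by a factor very close to one. A coin toss either removes this factor or, with small probability, turns it into a charged defect at the next scale. Every step is an exact coupling, and in the limit only neutral defects are left.

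The delicate point is that the neutral defects carry arbitrary weights and accumulate over all scales. They must not spoil the constant in \eqref{eq:heuristic}. By construction they are well separated at each scale. Hence they can all be collapsed to points by a map whose Lipschitz constant is close to one, and we build the spin waves from this map.

Several ingredients are borrowed. The relative rotation of concentric shells goes back to Dobrushin and Shlosman \cite{DS}; see also \cite{Pfi}, and \cite{Wu} for bounds on characteristic functions. The exponent in \eqref{eq:heuristic} is that of McBryan and Spencer \cite{MS}. Ioffe, Shlosman, and Velenik \cite{ISV} treat a rough \emph{invariant} perturbation as a dilute percolation on which the spin wave is kept constant. The multiscale reduction to neutral clusters by convex combinations is the strategy of \cite{FS}, where it is carried out for Coulomb gases. Islands and witnesses come from the work of G\'acs \cite{Gac}, in the form given in \cite{DRS}.

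\section{Notation and preliminaries}

We write $B(z,r)$ for the closed Euclidean disc, and also for the set of its lattice points. Angles are integrated with respect to the normalized Haar measure, and $\dd\theta_A$ refers to the angles in $A\subset\ZZ^2$. For $\theta\in\TT^{\ZZ^2}$ and a real function $f$, we let $(\theta+f)_x=\theta_x+f(x)$.

A function $F$ has \emph{charge} $m\in\ZZ$ if $F(\theta+t)=e^{\iota mt}F(\theta)$ for all constants $t$. It is \emph{invariant} if $m=0$, and \emph{$p$-periodic} if $F(\theta+2\pi/p)=F(\theta)$. For a bounded Borel function $F$ we set
\[
F_m(\theta):=\int_\TT e^{-\iota mt}F(\theta+t)\dd t,\qquad F^*(\theta):=\int_\TT|F(\theta+t)|\dd t .
\]
Then $F_m$ has charge $m$ and $|F_m|\le F^*$. We also write $\overline{\!F}{}^{\,\TT}$ for the average $F_0$.

A \emph{weight} is a positive Borel function $w$, bounded and bounded away from zero, together with a finite set $\supp w$ of sites on which it depends. A \emph{system} is a family $\W$ of weights such that each site lies in finitely many supports. For a finite set $A$, let $w_A$ be the product of the weights whose support meets $A$, and put
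\[
Z_A:=\int w_A\dd\theta_A,\qquad \pi_AF:=\frac1{Z_A}\int Fw_A\dd\theta_A .
\]
We have $\pi_B\pi_A=\pi_B$ for $A\subset B$. A random field $\theta$ is \emph{Gibbs for $\W$} if $\pi_A$ is the conditional law of $\theta_A$ given $\theta_{A^c}$, for all finite $A$. It is enough to check this on arbitrarily large sets. If $\W$ is random and measurable with respect to a $\sigma$-algebra $\F$, we say that $\theta$ is Gibbs for $\W$ \emph{given $\F$} when its conditional law has this property.

\subsection{Stiffness}
We call $g\colon\RR\to(0,\infty)$ \emph{$I$-log-convex} if $\log g(t)+It^2/2$ is convex. The property is preserved by translations and, by H\"older's inequality, by positive mixtures.

\begin{lemma}\label{lem:fourier}
Let $g$ be $2\pi$-periodic and $I$-log-convex, with $I>0$. Then
\[
\Big|\int_\TT e^{\iota mt}g\Big|\le\Big(1+\frac{m^2}{I}\Big)^{-1/2}\int_\TT g\qquad\text{for all }m\in\ZZ .
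\]
If $g\in C^2$, then also $\int_\TT|g'|\le\sqrt I\int_\TT g$.
\end{lemma}

\begin{proof}
By mollification we may assume that $g=e^{-v}$ is $C^2$, and we normalize $\int g=1$. An integration by parts gives $\int(v')^2g=\int v''g\le I$, which implies the second claim. Write $\int e^{\iota mt}g=re^{\iota\alpha}$ with $r\ge0$. Then
\[
mr=\int m\cos(mt-\alpha)\,g=\int\sin(mt-\alpha)\,v'g .
\]
Since $\int\sin^2(mt-\alpha)g\le1-r^2$, we obtain $m^2r^2\le I(1-r^2)$.
\end{proof}

\begin{definition}\label{def:stiff}
Let $\W_*$ be a system of invariant weights whose supports have diameter at most $R_0$. We say that $\W_*$ has \emph{stiffness at most $K$ with range $R_0$} if the following holds. Let $f\in C^2(\RR^2)$ have compactly supported gradient, with $|\nabla f|\le a$ and $|\nabla^2f|\le b\le a$. Let $U:=\{\dist(\cdot,\supp\nabla f)\le R_0\}$, and let $|U|$ be its area. Then, for every $\theta$, the function $t\mapsto Z_{U\cap\ZZ^2}(\theta+tf)$ is $I$-log-convex with $I=K(a^2+R_0ab)|U|$.
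\end{definition}

By the invariance of the Haar measure, $Z_A(\theta+tf)=\int w_A(\theta+tf)\dd\theta_A$. We will use this identity without further mention.

\begin{lemma}\label{lem:bare}
If $V_e''\le K$, then the weights $\exp(-V_e(\theta_x-\theta_y))$ have stiffness at most $K$ with range $3$.
\end{lemma}

\begin{proof}
By Taylor's formula, $\sum_{i=1,2}(f(x+e_i)-f(x))^2\le(a+b)^2\le a^2+3ab$. The sum vanishes unless $\dist(x,\supp\nabla f)\le1$, which holds for at most $|U|$ sites. Thus $t\mapsto w_{U\cap\ZZ^2}(\theta+tf)$ is $I$-log-convex, and so is its integral.
\end{proof}

\subsection{Results for the $XY$ model}\label{sec:XY}
This subsection is not needed for Theorem~\ref{thm:clock}. For $m\ge2$, let $\mathcal Z_m(\xi)$ be the $XY$ partition function of $\{0,\dots,m\}^2$ with boundary angles $\xi$. It includes the edges with at least one interior endpoint. For a real function $f$ on the boundary we set
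\[
Q_m(f):=-\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}\log\mathcal Z_m(tf),\qquad\Upsilon_m:=Q_m(x_1/m).
\]
Expand the edge weights in Fourier series. Then $Q_m(f)$ is the variance of $\sum_en_e\nabla_ef$, for any extension of $f$, where $n$ is an integer current which is divergence free in the interior and has the Bessel weights $\prod_eI_{n_e}(\beta)$. In particular $Q_m$ is a nonnegative quadratic form which vanishes on constants. If $n$ is written as the rotated gradient of a height function, $4\pi^2\Upsilon_m$ becomes the coefficient $a_m(\beta)$ of \cite[Section 2]{OAI}.

Let $G_\beta$ be the two-point function in the free state. We use the following results.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $\beta\ge\beta_c$ and $x\ne0$ we have $G_\beta(x)\ge1/(8|x|)$, see \cite[Theorem 1]{vEL}.
\item The limit $\Upsilon(\beta):=\lim_m\Upsilon_m$ exists. For $\beta\ge\beta_c$ it is positive and $G_\beta(ne_1)=n^{-1/(2\pi\Upsilon(\beta))+o(1)}$. Moreover $\Upsilon(\beta_c)=2/\pi$. See \cite[Sections 2, 4, and 6]{OAI}.
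\item The free states of the standard clock model, and of the $XY$ model with the crystal field $W_x=-h\cos(p\theta_x)$, $h\ge0$, exist and are translation invariant. Their two-point functions dominate $G_\beta$. This follows from Ginibre's inequalities \cite{Gin}.
\end{enumerate}
The proof of Theorem~\ref{thm:field} does not depend on (b) if $\Upsilon$ is defined as $\liminf_m\Upsilon_m$.

The first step of the next proof combines Ginibre's duplication with the argument of Regev and Stephens-Davidowitz \cite{RSD}; compare the finite comparison rules in \cite[Section 2]{OAI}.

\begin{lemma}\label{lem:true}
If $K>\Upsilon(\beta)$, then the $XY$ model has stiffness at most $K$ with range $R_0$ for all large $R_0$.
\end{lemma}

\begin{proof}
\step{1}{constant boundary values are the stiffest}
Let $\xi',\xi''$ be real boundary data. In the product $\mathcal Z_m(\xi'+\xi'')\mathcal Z_m(\xi'-\xi'')$ we write the two configurations as $\theta'+\theta''$ and $\theta'-\theta''$. This substitution preserves the Haar measure, and the integrand becomes $\exp(2\beta\sum_e\cos\nabla_e\theta'\cos\nabla_e\theta'')$. Expanding the exponential, we see that the product is a positive semidefinite kernel in $(\xi',\xi'')$. The Cauchy--Schwarz inequality at the points $(\xi\pm tf)/2$ gives
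\[
\mathcal Z_m(\xi)^2\mathcal Z_m(tf)^2\le\mathcal Z_m(\xi+tf)\mathcal Z_m(\xi-tf)\mathcal Z_m(0)^2 .
\]
We compare the terms of order $t^2$ in the logarithms. It follows that $t\mapsto\mathcal Z_m(\xi+tf)$ is $Q_m(f)$-log-convex for every $\xi$.

\step{2}{summation over cells}
Fix $m$ with $\Upsilon_m+4\beta/m<K$, and tile the plane by closed squares of side $m$. Let $f$ be as in Definition~\ref{def:stiff} and let $R_0\ge2m$. The cells that meet $\supp\nabla f$ lie in $U$, so there are at most $|U|/m^2$ of them. The weights of the edges which belong to none of these cells do not depend on $t$.

On each of these cells, $f$ differs by at most $m^2b$ from an affine function with slope at most $a$. By the symmetries of the square, $Q_m(v\cdot x)=\Upsilon_mm^2|v|^2$. Hence $Q_m(f)\le\Upsilon_mm^2a^2+C_{m,\beta}\,ab$ on the cell. The $4m$ edges on its boundary contribute at most $4m\beta a^2$. We integrate first over the interiors of the cells and then over the other sites of $U$. This gives the claim as soon as $KR_0m^2\ge C_{m,\beta}$.
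\end{proof}

\section{Defects}

\subsection{Definitions and basic facts}
The whole construction is an iteration of one operation. It changes the weights inside separated boxes and pays for the change with rare marks.

\begin{lemma}[Replacement]\label{lem:replace}
Let $\theta$ be Gibbs for $\W$. Let $B_i\subset B_i^+$ be countably many finite sets, where $B_i$ may be empty. Assume that $B_j\cap B_i^+=\emptyset$ for $j\ne i$ and that each site lies in finitely many $B_i^+$. Let $\W_i\subset\W$ be disjoint finite families such that $\W_i$ contains all the weights that meet $B_i$, and let $\W_i'$ be further finite families of weights. Assume that all weights in $\W_i\cup\W_i'$ are supported in $B_i^+$ and that, for some $q\in(0,1/4]$,
\[
G_i:=\frac{\int\prod_{w\in\W_i}w\dd\theta_{B_i}}{\int\prod_{w\in\W_i'}w\dd\theta_{B_i}}\qquad\text{satisfies}\qquad|G_i-1|\le q .
\]
Then there are a field $\theta'$, equal to $\theta$ outside $\bigcup_iB_i$, and a random set of marked indices with the following properties.
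\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Given the marks, $\theta'$ is Gibbs for the system obtained from $\W$ by replacing each $\W_i$ with $\W_i'$ and adding the weight $G_i-(1-2q)$ for each marked $i$.
\item Given $\theta$ and $\theta'$, the indices are marked independently, each with probability at most $3q$.
\item Given $\theta'$ and the marks, $\theta$ is obtained from $\theta'$ by resampling the boxes $B_i$ independently according to the kernels $\pi_{B_i}$ of $\W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We obtain $\theta'$ by resampling each $B_i$, independently, with density proportional to $\prod_{w\in\W_i'}w$. Let $\W'$ be the system in which each $\W_i$ is replaced by $\W_i'\cup\{G_i\}$, where $G_i$ has support $B_i^+\setminus B_i$. We claim that $\theta'$ is Gibbs for $\W'$.

Given a finite set $A_0$, let $A$ be the union of $A_0$ and of the boxes $B_i$ with $B_i^+\cap A_0\ne\emptyset$. For every $i$, either $B_i\subset A$ or $B_i^+\cap A=\emptyset$. By the definition of $G_i$, the kernels $\pi_A$ of $\W$ and of $\W'$ have the same marginal on $A\setminus\bigcup_iB_i$. Therefore, given $\theta_{A^c}$, the law of $\theta'_A$ is the kernel $\pi_A$ of $\W'$. This kernel depends only on spins at which $\theta=\theta'$. The new spins outside $A$ are generated from $\theta_{A^c}$ and from independent randomness. The claim follows.

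Now mark $i$ with probability $1-(1-2q)/G_i(\theta')$, independently for different $i$. This number lies in $(0,3q]$, which gives (ii). Only finitely many of these probabilities depend on the spins in a given finite set. By Bayes' formula, conditioning on the marks multiplies $G_i$ by the probability of the observed outcome. The result is $G_i-(1-2q)\ge q$ if $i$ is marked, and a constant otherwise. This proves (i).

Finally, given the spins outside the boxes, the old spins in the boxes are independent with laws $\pi_{B_i}$. They are also independent of the new spins and of the marks. This is (iii).
\end{proof}

We will apply the lemma conditionally on earlier marks, always with fresh randomness. If the weights in $\W$ and in all $\W_i'$ are $p$-periodic, then so are the new weights.

\begin{definition}\label{def:red}
Fix $p$ and a system $\W_*$ with range $R_0$. A random field $\theta$ is \emph{$\delta$-reducible to $\W_*$} if, on an extension of the probability space, there are a $\sigma$-algebra $\F_0$, an $\F_0$-measurable set $X_0\subset\ZZ^2$, and a field $\theta^0$ such that:
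\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item given $\F_0$, the field $\theta^0$ is Gibbs for $\W_*$ together with $\F_0$-measurable $p$-periodic weights $F^x$, $x\in X_0$, supported in $B(x,R_0)$;
\item $\PP(S\subset X_0)\le\delta^{\#S}$ for every finite $S\subset\ZZ^2$;
\item given $\F_0$ and $\theta^0$, the field $\theta$ is obtained from $\theta^0$ by at most two rounds of independent resamplings of nonadjacent sites, with $\F_0$-measurable $p$-periodic nearest neighbor weights.
\end{enumerate}
We call the weights $F^x$ \emph{charged defects}.
\end{definition}

\subsection{Defects associated to clock fields}
For $t\in\TT$ let $[t]$ be $t$ rounded down to a multiple of $2\pi/N$.

\begin{proposition}\label{prop:entry}
Assume that $q:=4\pi\sqrt K/N\le1/4$, and let $\varphi$ be Gibbs for \eqref{eq:clock}. Then $\varphi=[\theta]$ for a field $\theta$ which is $3q$-reducible, with $p=N$ and any $R_0\ge2$, to the system of the weights $\exp(-V_e(\theta_x-\theta_y))$.
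\end{proposition}

\begin{proof}
We add to the angles $\varphi_x$ independent uniform variables in $[0,2\pi/N)$. The resulting field $\theta$ is Gibbs for the $N$-periodic weights $\exp(-V_e([\theta_x]-[\theta_y]))$.

Let $g(t)$ be the product of the four factors $e^{-V_e}$ at a site, as a function of the angle $t$ at that site, with arbitrary fixed values at the neighbors. It is $4K$-log-convex. By Lemma~\ref{lem:fourier},
\begin{equation}\label{eq:riemann}
\Big|\int_\TT g([t])\dd t-\int_\TT g(t)\dd t\Big|\le\frac{2\pi}N\int_\TT|g'|\le q\int_\TT g .
\end{equation}

First we apply Lemma~\ref{lem:replace} with $B_x=\{x\}$ for all even sites $x$, where $B_x^+$ consists of $x$ and its neighbors. In the four weights at $x$ we replace $[\theta_x]$ by $\theta_x$. The hypothesis on $G_x$ is \eqref{eq:riemann}. Each marked $x$ leaves a weight supported on its neighbors.

Next we apply the lemma with $B_y=\{y\}$ for all odd sites $y$ without marked neighbors. Only the four edge weights meet such a site, and in them we replace $[\theta_y]$ by $\theta_y$. Again \eqref{eq:riemann} applies.

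If an odd site $y$ has a marked neighbor, we write each of its four edge weights as $\exp(-V_e(\theta_x-\theta_y))$ times an $N$-periodic weight. We assign the latter to a marked neighbor of $y$. Let $X_0$ be the set of sites marked in either round, let $\F_0$ be generated by $X_0$, and let $F^x$ be the product of the extra weights belonging to $x\in X_0$. It is supported in $B(x,2)$. Properties (R1)--(R3) follow from (i)--(iii) of Lemma~\ref{lem:replace}.
\end{proof}

\section{Proofs}

All the results of the introduction are consequences of the following statement. In it, $u^{-1}$ stands for the complex conjugate of $u$.

\begin{theorem}\label{thm:general}
Let $\kappa>2$, $0<\gamma<\kappa-2$, $\vartheta\in(0,1)$, and $R_0\ge1$. There are $\delta,C>0$, depending only on these numbers, with the following property. Let $p\ge4$ and $K>0$ satisfy $p^2\ge4\pi\kappa K$. Let $\W_*$ have stiffness at most $K$ with range $R_0$, and let $\theta$ be $\delta$-reducible to $\W_*$. Let $u_x=O(\theta_x)$, where $O$ is Borel, $|O|\le1$, and $O(t+2\pi/p)=e^{2\pi\iota/p}O(t)$.

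Then $u$ can be coupled with a field $\psi$, $|\psi_x|\le1$, which satisfies i) and ii) of Theorem~\ref{thm:clock} with the constant $C$. The selection rule iii) holds with the exponent $\min\{\gamma,\kappa/2\}$. Moreover,
\begin{equation}\label{eq:twopoint}
|\EE[u_x\overline{u_y}]|\le C(1+|x-y|)^{-\min\{\gamma,\,\vartheta/(2\pi K)\}} .
\end{equation}
\end{theorem}

We fix the parameters in the following order. Choose $\kappa'$ and $\gamma'$ with
\[
\max\{2+\gamma,\ \vartheta\kappa,\ 8\kappa/9\}<\kappa'<\kappa,\qquad\gamma<\gamma'<\kappa'-2 .
\]
Choose $s>0$ so small that
\begin{equation}\label{eq:s}
(1+s)(4+\gamma')<4+2\gamma',\qquad\gamma'':=\frac{2+\gamma'}{1+s}-2>\gamma .
\end{equation}
Since $\kappa'<\kappa$, there is $\tau\in(0,1/10)$ such that
\begin{equation}\label{eq:tau}
\Big(1+\frac{2\kappa\tau}{1+\tau}\Big)^{1/2}\ge\sigma^{\kappa'},\qquad\text{where }\sigma:=1+\tau+\tau^2 .
\end{equation}
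Choose $\omega\in(0,\tau^2)$ so small that
\begin{equation}\label{eq:omega}
\frac{(1+\omega)^3(2\tau+\tau^2)}{(\tau-8\omega)^2}\le\frac{2(1+\tau)}\tau .
\end{equation}
Finally, let $\ell_0$ be large and set
\[
\ell_{k+1}:=\ell_k^{1+s},\qquad M_k:=\ell_k^s,\qquad L_k:=\ell_{k+1}/100,\qquad\delta:=\ell_0^{-2-\gamma'} .
\]
All the conditions on $\ell_0$ below involve only $R_0$ and the parameters just chosen. They do not involve $K$ or $p$.

\subsection{Decay in absence of charged defects}
A \emph{neutral family} is a system $\N$ of invariant weights with the following structure. Each weight has a level $k\ge0$ and a center $c\in\ZZ^2$, and its support is $B(c,2\ell_k)$. The centers of different weights of level $k$ are at distance larger than $L_k$. No bound on the size or on the regularity of these weights is assumed.

We say that $(z,r)$ is \emph{clear} if every weight of $\N$ that meets $B(z,2r)$ has a level $k$ with $\ell_{k+1}\le r$. In this subsection $Z_A$ and $\pi_A$ refer to the system $\W_*\cup\N$. We put
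\[
I:=\frac{2\pi K(1+\tau)}\tau,\qquad\lambda_m:=\Big(1+\frac{m^2}I\Big)^{-1/2},\qquad\alpha(m):=\kappa'\min\Big\{1,\frac{m^2}{4\pi\kappa K}\Big\}.
\]
Recall that $1+xy\ge(1+y)^x$ for $x\in[0,1]$ and $y\ge0$. Thus \eqref{eq:tau} gives
\begin{equation}\label{eq:lambda}
\lambda_m\le\sigma^{-\alpha(m)} .
\end{equation}

\begin{lemma}[One shell]\label{lem:shell}
Let $r\ge\ell_0$, let $(z,r)$ be clear, and let $D:=B(z,(1+\tau)r)$. Let $F$ be a bounded function of charge $m$ which depends only on the spins in $B(z,r)$. Then there is a function $F'$ of charge $m$, depending only on the spins in $B(z,\sigma r)$, such that $|F'|\le\lambda_m|F|$ and $\pi_DF'=\pi_DF$.
\end{lemma}

\begin{proof}
\step{1}{a spin wave which is constant on the defects}
For each level $k$ we define $\Phi_k\colon\RR^2\to\RR^2$ as follows. It is the identity outside the disjoint discs $B(c,L_k/2)$ around the centers of level $k$. Inside such a disc it is radial, it sends $B(c,4\ell_k)$ to $c$, and it maps the radii $[4\ell_k,L_k/2]$ affinely onto $[0,L_k/2]$. The map $\Phi_k$ moves points by at most $4\ell_k$, and its Lipschitz constant is at most $(1-800/M_k)^{-1}$.

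Let $n$ be the largest index with $\ell_{n+1}\le r$, and let $\Phi:=\Phi_n\circ\dots\circ\Phi_0$. If there is no such index, let $\Phi$ be the identity. For large $\ell_0$ we have:
\begin{itemize}[leftmargin=*]
\item $\Phi$ is $(1+\omega)$-Lipschitz, because $\sum_k1/M_k$ is small;
\item $\Phi$ moves points by at most $8\ell_n\le8r/M_0\le\omega r$;
\item $\Phi$ is constant on $B(c,3\ell_k)$ for every center $c$ of level $k\le n$, because the maps of lower level move points by at most $\ell_k$ in total.
\end{itemize}

Let $\phi$ be equal to $1$ on $[0,(1+4\omega)r]$, equal to $0$ on $[(1+\tau-4\omega)r,\infty)$, and affine in between. Let $f$ be the convolution of $\phi(|\Phi(\cdot)-z|)$ with a standard mollifier of radius $\sqrt{\ell_0}$. Then
\[
|\nabla f|\le a:=\frac{1+\omega}{(\tau-8\omega)r},\qquad|\nabla^2f|\le b:=\frac{Ca}{\sqrt{\ell_0}} .
\]
We take $\ell_0$ so large that $R_0b\le\omega a$ and $\sqrt{\ell_0}+R_0<\omega\ell_0$. Then $f=1$ on $B(z,(1+2\omega)r)$ and $f=0$ outside $B(z,(1+\tau-2\omega)r)$. The set $U$ of Definition~\ref{def:stiff} is contained in the shell $A:=D\setminus B(z,r)$, so \eqref{eq:omega} yields
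\begin{equation}\label{eq:cost}
K(a^2+R_0ab)|U|\le K(1+\omega)a^2\pi(2\tau+\tau^2)r^2\le I .
\end{equation}

\step{2}{the cost of a twist}
Let $\theta^{(t)}$ be obtained from $\theta$ by adding $t$ to the angles in $B(z,r)$. We claim that the $2\pi$-periodic function $t\mapsto Z_A(\theta^{(t)})$ is $I$-log-convex. Since $\theta^{(t)}=\theta+tf$ outside $A$, it is equal to $\int w_A(\theta+tf)\dd\theta_A$.

A weight of $\N$ that meets $A$ has level $k\le n$, because $(z,r)$ is clear. By Step 1, $f$ is constant on the disc of radius $3\ell_k-\sqrt{\ell_0}$ around its center. Hence this weight does not meet $U$, and it does not depend on $t$. Next consider a weight of $\W_*$ that does not meet $U$. Its support lies in a disc of radius $R_0$ on which $f$ is constant, so this weight does not depend on $t$ either.

Thus $Z_A(\theta^{(t)})$ is a positive mixture of the functions $Z_{U\cap\ZZ^2}(\theta+tf)$ of the system $\W_*$. The claim follows from Definition~\ref{def:stiff} and \eqref{eq:cost}.

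\step{3}{averaging over the twist}
Define
\[
J(\theta):=\frac{\int_\TT e^{\iota mt}Z_A(\theta^{(t)})\dd t}{\int_\TT Z_A(\theta^{(t)})\dd t},\qquad F':=FJ .
\]
By Step 2 and Lemma~\ref{lem:fourier}, $|J|\le\lambda_m$. The function $J$ is invariant, so $F'$ has charge $m$. All the weights that meet $D$ have diameter at most $\omega r<\tau^2r$. Hence $F'$ depends only on the spins in $B(z,\sigma r)$, and it does not depend on those in $A$.

Let $w_{\rm in}$ be the product of the weights that meet $B(z,r)$ but not $A$. These weights are supported in $B(z,r)$, so $w_{\rm in}(\theta^{(t)})=w_{\rm in}(\theta)$. Moreover, $F(\theta^{(t)})=e^{\iota mt}F(\theta)$ and $F'(\theta^{(t)})=F'(\theta)$. We integrate over $A$, substitute $\theta^{(t)}$ for $\theta$, and average over $t$. This gives
\begin{align*}
\int Fw_D\dd\theta_D&=\int Fw_{\rm in}\Big(\int_\TT e^{\iota mt}Z_A(\theta^{(t)})\dd t\Big)\dd\theta_{B(z,r)}\\
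&=\int F'w_{\rm in}\Big(\int_\TT Z_A(\theta^{(t)})\dd t\Big)\dd\theta_{B(z,r)}=\int F'w_D\dd\theta_D .\qedhere
\end{align*}
\end{proof}

\begin{proposition}[Decay of charged functions]\label{prop:decay}
Let $r\ge\ell_0$ and $R\ge4r$, and assume that $(z,r')$ is clear for all $r'\in[r,R]$. Let $F$ be bounded and depend only on the spins in $B(z,r)$. Assume that the integers $m$ with $F_m\not\equiv0$ lie in one residue class modulo $p$ and satisfy $|m|\ge m_1\ge1$. Then
\[
|\pi_{B(z,R)}F|\le C_*\Big(\frac rR\Big)^{\alpha(m_1)}\pi_{B(z,R)}F^* ,
\]
where $C_*$ depends only on $\kappa$ and $\tau$.
\end{proposition}

\begin{proof}
Write $\pi=\pi_{B(z,R)}$ and $n:=\lfloor\log(R/r)/\log\sigma\rfloor\ge2$. We apply Lemma~\ref{lem:shell} to $F_m$ at the radii $r,\sigma r,\dots,\sigma^{n-1}r$. This gives
\[
|\pi F_m|\le\lambda_m^n\,\pi F^*\le\lambda_m^2\lambda_{m_1}^{n-2}\,\pi F^* .
\]
Since $p^2/I\ge2\kappa\tau/(1+\tau)$, the sum of $\lambda_m^2$ over a residue class modulo $p$ is bounded in terms of $\kappa$ and $\tau$. By \eqref{eq:lambda}, $\lambda_{m_1}^{n-2}\le\sigma^{3\kappa}(r/R)^{\alpha(m_1)}$.

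The Fej\'er means of $\sum_mF_m$ converge to $F$ boundedly and almost everywhere, and $\pi$ has a density. As the series $\sum_m\pi F_m$ converges absolutely, its sum is $\pi F$.
\end{proof}

The assumptions $p\ge4$ and $p^2\ge4\pi\kappa K$ and the choice of $\kappa'$ imply
\begin{equation}\label{eq:alpha}
\alpha(p)=\kappa',\qquad\alpha(p-1)\ge\tfrac9{16}\kappa'\ge\tfrac\kappa2,\qquad2\alpha(1)\ge\min\Big\{\gamma,\frac\vartheta{2\pi K}\Big\}.
\end{equation}

\subsection{Removal of charged defects}
We construct increasing $\sigma$-algebras $\F_k$, fields $\theta^k$, and $\F_k$-measurable sets $X_0\supset X_1\supset\cdots$ with the following property.
\begin{itemize}[leftmargin=2.6em]
\item[(P$_k$)] Given $\F_k$, the field $\theta^k$ is Gibbs for the union of $\W_*$, of a neutral family $\N_k$ with levels less than $k$, and of $p$-periodic weights $F^{k,x}$, $x\in X_k$, supported in $B(x,\ell_k)$.
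\end{itemize}
For $k=0$ this is (R1), with $\N_0=\emptyset$. Assume that (P$_k$) holds.

An \emph{island} is a nonempty set $Y\subset X_k$ with $\operatorname{diam}Y\le\ell_k$ and $\dist(Y,X_k\setminus Y)>L_k$. Since $L_k>\ell_k$, distinct islands are disjoint and at distance larger than $L_k$. The \emph{center} $c$ of $Y$ is its first point in the lexicographic order. We set
\[
B_Y:=B(c,L_k/4),\qquad B_Y^+:=B(c,L_k/3),\qquad F^Y:=\prod_{x\in Y}F^{k,x}.
\]
The weight $F^Y$ is supported in $B(c,2\ell_k)$. The sets $B_Y^+$ are pairwise disjoint. Every weight that meets $B_Y$ is supported in $B_Y^+$, and it either belongs to $\W_*\cup\N_k$ or is a factor of $F^Y$.

We apply Lemma~\ref{lem:replace}, given $\F_k$, to the boxes $B_Y$. Among the weights that meet $B_Y$, we replace the factors of $F^Y$ by the single invariant weight $(F^Y)_0$, the average of $F^Y$ over all rotations. We keep the others. If $\pi$ denotes the kernel of $\W_*\cup\N_k$ in $B_Y$, then
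\[
G_Y=\frac{\pi F^Y}{\pi(F^Y)_0}.
\]
The function $F:=F^Y-(F^Y)_0$ has charges in $p\ZZ\setminus\{0\}$, and $F^*\le2(F^Y)_0$. All pairs $(c,r')$ with $r'\ge\ell_k$ are clear for $\N_k$. Proposition~\ref{prop:decay}, with $r=2\ell_k$ and $R=L_k/4$, gives
\begin{equation}\label{eq:qk}
|G_Y-1|\le q_k:=2C_*\Big(\frac{800}{M_k}\Big)^{\kappa'}\le\frac14 .
\end{equation}

Let $\theta^{k+1}$ be the resulting field, and let $\F_{k+1}$ be generated by $\F_k$ and by the new marks. We obtain $\N_{k+1}$ from $\N_k$ by adding the weights $(F^Y)_0$, with level $k$ and center $c$. The set $X_{k+1}$ consists of two kinds of points:
\begin{itemize}[leftmargin=*]
\item the points of $X_k$ that belong to no island, which keep their weights;
\item the centers of the marked islands, with the weights $G_Y-(1-2q_k)$.
\end{itemize}
This establishes (P$_{k+1}$).

\begin{proposition}[Sparsity]\label{prop:sparse}
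For all $k\ge0$ and $x\in\ZZ^2$ we have $\PP(x\in X_k)\le\ell_k^{-2-\gamma'}$.
\end{proposition}

\begin{proof}
We call the pair $(0,x)$ \emph{active} if $x\in X_0$. We call $(k+1,x)$ active if $x$ is the center of a marked island of $X_k$. Put $\mathfrak p_0:=\delta$ and $\mathfrak p_{k+1}:=3q_k$. By (R2), Lemma~\ref{lem:replace}(ii), and successive conditioning, all pairs in a finite set $S$ are active with probability at most $\mathfrak p(S):=\prod_{(j,y)\in S}\mathfrak p_j$.

We define deterministic families $\mathcal S_k(x)$ of \emph{witnesses}. The only member of $\mathcal S_0(x)$ is $\{(0,x)\}$. The members of $\mathcal S_{k+1}(x)$ are the sets
\[
S\cup\{(k+1,x)\}\qquad\text{and}\qquad S\cup S',
\]
where $S\in\mathcal S_k(x)$, $S'\in\mathcal S_k(y)$, and $\ell_k/2<|x-y|\le2L_k$.

Suppose that $x\in X_k$ belongs to no island. Then $X_k\cap B(x,\ell_k/2)$ is not an island, so there is $y\in X_k$ with $\ell_k/2<|x-y|\le2L_k$. It follows by induction that, if $x\in X_k$, then some member of $\mathcal S_k(x)$ consists of active pairs.

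All the sites occurring in a member of $\mathcal S_k(x)$ lie within distance $2\sum_{j<k}L_j\le\ell_k/25$ of $x$. Hence the two unions above are disjoint unions. The numbers $v_k:=\sum_{S\in\mathcal S_k(x)}\mathfrak p(S)$ do not depend on $x$. They bound $\PP(x\in X_k)$ and satisfy
\[
v_0=\ell_0^{-2-\gamma'},\qquad v_{k+1}\le3q_kv_k+\ell_{k+1}^2v_k^2 .
\]
If $v_k\le\ell_k^{-2-\gamma'}$, then \eqref{eq:qk} gives
\[
\ell_{k+1}^{2+\gamma'}v_{k+1}\le6C_*800^{\kappa'}M_k^{2+\gamma'-\kappa'}+\ell_k^{(1+s)(4+\gamma')-4-2\gamma'} .
\]
Both exponents are negative, by the choice of $\gamma'$ and by \eqref{eq:s}. So the right-hand side is at most $1$ if $\ell_0$ is large.
\end{proof}

\subsection{The limit field}
From now on $\ell_0$ is fixed, and constants may depend on it. Let $\F_\infty$ be generated by all the $\F_k$, and let $\N:=\bigcup_k\N_k$. For $x\in\ZZ^2$ we define
\[
\rho(x):=\sup\big(\{\ell_0\}\cup\{\ell_{k+1}\colon X_k\cap B(x,5\ell_{k+1})\ne\emptyset\}\big).
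\]
By Proposition~\ref{prop:sparse}, $X_k$ meets $B(x,5\ell_{k+1})$ with probability at most $C\ell_{k+1}^{-\gamma''}$. Since $\gamma''>\gamma$,
\begin{equation}\label{eq:moment}
\EE[\rho(x)^\gamma]\le C .
\end{equation}
In particular, almost surely $\rho(x)=\ell_{n(x)}$ with $n(x)<\infty$, for all $x$. For $k\ge n(x)$, no charged defect and no set $B_Y^+$ of stage $k$ meets $B(x,4\ell_{k+1})$. Therefore, on every finite set the spins and the weights are eventually constant, and the charged defects disappear. We denote the limit of $\theta^k$ by $\theta^\infty$. For the same reason,
\begin{equation}\label{eq:clear}
(x,r)\text{ is clear for }\N\text{ whenever }r\ge\rho(x).
\end{equation}

\begin{proposition}[Exact symmetry]\label{prop:sym}
Given $\F_\infty$, the field $\theta^\infty$ is Gibbs for $\W_*\cup\N$, and its law is invariant under all rotations.
\end{proposition}

\begin{proof}
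Let $A$ be finite, let $F$ be a bounded local function, and let $\Xi$ be bounded and $\F_j$-measurable. Let $\pi_A^k$ be the kernel of the system in (P$_k$). For $k\ge j$ we have $\EE[\Xi F(\theta^k)]=\EE[\Xi\,(\pi_A^kF)(\theta^k)]$. Both integrands are almost surely eventually constant in $k$. Dominated convergence, and then the arbitrariness of $j$, give the Gibbs property.

Let $F$ be a local character of charge $m\ne0$. By \eqref{eq:clear} we may apply Proposition~\ref{prop:decay} and let $R\to\infty$. This gives $\EE[F(\theta^\infty)\,|\,\F_\infty]=0$. Since characters determine the law, the invariance follows.
\end{proof}

\begin{proposition}[Locality of the reconstruction]\label{prop:local}
There are $\F_\infty$-measurable random functions $O^x$ with the following properties. The function $O^x$ depends only on the spins in $B(x,\rho(x))$, it satisfies $|O^x|\le1$, and $O^x(\theta+2\pi/p)=e^{2\pi\iota/p}O^x(\theta)$. For all $x_1,\dots,x_n$ and $s_j\in\{\pm1\}$,
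\begin{equation}\label{eq:factor}
\EE\Big[\prod_ju_{x_j}^{s_j}\,\Big|\,\F_\infty,\theta^\infty\Big]=\prod_jO^{x_j}(\theta^\infty)^{s_j}
\end{equation}
on the event that the discs $B(x_j,\rho(x_j))$ are pairwise disjoint.
\end{proposition}

\begin{proof}
Let $P_k$ be the kernel which resamples the boxes of stage $k$ independently, according to the system in (P$_k$). Let $P_{-1}$ be the kernel in (R3). All these kernels commute with the rotation by $2\pi/p$.

Each stage uses the earlier fields only through the current field and the marks. Hence Lemma~\ref{lem:replace}(iii) shows that, for every bounded local $F$ and every $k$,
\begin{equation}\label{eq:back}
\EE\big[F(\theta)\,\big|\,\F_\infty,\theta^k,\theta^{k+1},\dots\big]=(P_{k-1}\cdots P_0P_{-1}F)(\theta^k).
\end{equation}

Take $F(\theta)=O(\theta_x)$. Then $P_{-1}F$ depends only on the spins in $B(x,\ell_0)$. If a function depends only on the spins in $B(x,\ell_k)$, then its image under $P_k$ depends only on those in $B(x,\ell_k+2L_k/3)\subset B(x,\ell_{k+1})$. For $k\ge n(x)$, no box of stage $k$ meets $B(x,\rho(x))$. So the functions in \eqref{eq:back} are constant in $k$ for $k\ge n(x)$, and we call their common value $O^x$. For these $k$ we also have $\theta^k=\theta^\infty$ on $B(x,\rho(x))$.

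All the boxes and sites which are resampled in the computation of $O^x$ lie in $B(x,\rho(x))$. If the discs are disjoint, no box is used for two different points, so each kernel maps the product to the product of the images. Letting $k\to\infty$ in \eqref{eq:back} gives \eqref{eq:factor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We split $O^x=\Psi^x+D^x$, where $\Psi^x:=(O^x)_1$ is the component of charge one, and we define
\[
\psi_x:=\Psi^x(\theta^\infty).
\]
Then $|\psi_x|\le1$, and rotating $\theta^\infty$ by $t$ multiplies $\psi$ by $e^{\iota t}$. Thus i) follows from Proposition~\ref{prop:sym}. The charges of $O^x$ lie in $1+p\ZZ$. Hence those of $D^x$ have modulus at least $p-1$, and $|D^x|\le2$.

\step{1}{proof of ii)}
Let $d:=|x-y|\ge1$ and $\rho:=\max\{\rho(x),\rho(y)\}$. Consider the $\F_\infty$-measurable event $\{16\rho\le d\}$. On it, \eqref{eq:factor} gives
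\[
\EE\big[(u_x-\psi_x)\overline{(u_y-\psi_y)}\,\big|\,\F_\infty,\theta^\infty\big]=D^x(\theta^\infty)\overline{D^y(\theta^\infty)} .
\]
By \eqref{eq:clear}, no weight meets both $B(x,d/4)$ and $B(y,d/4)$. The spins $\theta^\infty$ in these two discs are therefore independent given $\F_\infty$ and the remaining spins. We apply Proposition~\ref{prop:decay} in each disc, with $r=\rho$ and $R=d/4$. By \eqref{eq:alpha},
\[
\big|\EE\big[(u_x-\psi_x)\overline{(u_y-\psi_y)}\,\big|\,\F_\infty\big]\big|\le C(\rho/d)^{2\alpha(p-1)}\le C(\rho/d)^\gamma .
\]
On the event $\{16\rho>d\}$ the last bound is trivial. Taking expectations and using \eqref{eq:moment}, we obtain ii).

\step{2}{proof of \eqref{eq:twopoint}}
We repeat Step 1 with $O^x$ and $O^y$ in place of $D^x$ and $D^y$, and with $m_1=1$. By \eqref{eq:alpha} we obtain $|\EE[u_x\overline{u_y}\,|\,\F_\infty]|\le C(\rho/d)^\zeta$, where $\zeta:=\min\{\gamma,\vartheta/(2\pi K)\}$. We conclude again by \eqref{eq:moment}.

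\step{3}{proof of iii)}
Let $\rho:=\max_j\rho(x_j)$. On the event $\{16\rho\le d\}$ we insert $O^{x_j}=\Psi^{x_j}+D^{x_j}$ in \eqref{eq:factor} and expand the product. The term without any factor $D^{x_j}$ has the nonzero charge $\sum_js_j$. Its expectation given $\F_\infty$ vanishes by Proposition~\ref{prop:sym}.

Every other term contains some $D^{x_j}$ or its conjugate. Its remaining factors do not depend on the spins in $B(x_j,d/4)$. By Proposition~\ref{prop:decay} and \eqref{eq:alpha}, its expectation given $\F_\infty$ has modulus at most $C_n(\rho/d)^{\kappa/2}$. Thus, on the whole probability space, the conditional correlation has modulus at most $C_n(\rho/d)^{\min\{\gamma,\kappa/2\}}$. The claim follows from \eqref{eq:moment}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:clock}]
Let $\delta$ be given by Theorem~\ref{thm:general} for $\kappa=2\gamma+3$, $\vartheta=1/2$, and $R_0=3$. If $C_\gamma$ is large, then $N^2\ge C_\gamma K$ implies
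\[
N^2\ge4\pi\kappa K\qquad\text{and}\qquad\frac{4\pi\sqrt K}N\le\min\Big\{\frac14,\frac\delta3\Big\}.
\]
By Lemma~\ref{lem:bare} and Proposition~\ref{prop:entry}, Theorem~\ref{thm:general} applies with $p=N$ and $O(t)=\exp(\iota[t])$. Since $\kappa/2>\gamma$, it gives all three claims.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
The bound in ii) with $\gamma=3$ is summable over $y$, and $f(\e\,\cdot)$ is supported on $O(\e^{-2})$ sites. This proves \eqref{eq:white}. If $\e a_\e\to0$, then $a_\e u^\e$ and $a_\e\psi^\e$ have the same limits, and the law of $a_\e\psi^\e$ is rotation invariant. Finally, by (a) and (c) of Subsection~\ref{sec:XY}, the two-point function is at least $c_f\e$ on the support of $f(\e\,\cdot)$. This gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Choose $K>\Upsilon(\beta)$ such that $\kappa:=p^2/(4\pi K)>2+\gamma$. By Lemma~\ref{lem:true}, the $XY$ model has stiffness at most $K$ with some range $R_0\ge R$. We apply Lemma~\ref{lem:replace} with
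\[
B_x=\emptyset,\qquad B_x^+=B(x,R),\qquad\W_x=\{e^{-W_x}\},\qquad\W_x'=\emptyset .
\]
Then $G_x=e^{-W_x}$, and $|G_x-1|\le2h$ for $h\le1/8$. Hence $\theta$ is $6h$-reducible to the $XY$ model, with $\theta^0=\theta$. For small $h$, Theorem~\ref{thm:general} applies with $O(t)=e^{\iota t}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
The lower bound follows from (b) and (c) of Subsection~\ref{sec:XY}. For the upper bound, choose $K>\Upsilon(\beta)$ and $\vartheta<1$ with $\zeta\le\vartheta/(2\pi K)<1$. This is possible because $\zeta<\eta(\beta)\le1$, by (a) and (b). Let $R_0$ be given by Lemma~\ref{lem:true}, and let $\delta$ be given by Theorem~\ref{thm:general} for $\kappa=4$ and $\gamma=1$. None of these numbers depends on $N$.

By Proposition~\ref{prop:entry}, for large $N$ the clock field comes from a field which is $12\pi\sqrt\beta/N$-reducible to the $XY$ model. If $N$ is large enough, then this number is at most $\delta$ and $N^2\ge16\pi K$. The claim follows from \eqref{eq:twopoint}.
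\end{proof}

\end{document}
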